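\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{\textbf{The Optimal Sample Complexity of Learning Ising Models, based on the Density Power Divergence}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of observations needed to learn an Ising model is logarithmic in the number $p$ of variables and exponential in the width $\lambda$. The constant in the exponent, and the dependence on the accuracy $\alpha$, have remained undetermined. We show that $\Theta(e^{4\lambda}\alpha^{-2}\log(p/\delta))$ observations are necessary and sufficient to estimate every coupling, or to recover the graph, with confidence $1-\delta$. The implied constants are universal and the estimator runs in polynomial time. It tolerates a contamination level of order $\alpha e^{-4\lambda}$, which is also optimal. For binary Markov random fields of any fixed order $t$, the same statements hold with $2t$ in place of $4$. The method fits restricted models with one density power divergence and compares them with another, both with negative exponents.
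\end{abstract}

\noindent\underline{\textbf{keywords and phrases}}: density power divergence, Ising model, minimax rate, nuisance parameters, robustness, structure learning.

\section{Introduction}

Deciding which variables interact directly is a basic task of multivariate analysis, and for binary data the standard framework is the Ising model. Let $p$ be the number of variables, $\lambda$ the largest total interaction strength at a vertex, and $\alpha$ the weakest coupling to be detected. Santhanam and Wainwright (2012) proved a lower bound of order $\alpha^{-2}\log p$ on the sample size, and a separate one that is exponential in $\lambda$. They also stated a sufficient condition of order $\lambda^2e^{4\lambda}\alpha^{-4}\log p$ for an exhaustive search. Lower bounds with exponent $2$ appear in Bresler and Karzand (2020), for trees, and in Gangrade et al.\ (2020).

Efficient methods for general graphs began with Bresler (2015). For degree at most $d$ and couplings at most $b$, the interaction screening estimator of Vuffray et al.\ (2016) needs $\mathrm{poly}(d)e^{6bd}\alpha^{-2}\log p$ observations. Without a degree bound, Klivans and Meka (2017) obtained a sample size of order $e^{O(\lambda)}\alpha^{-4}$ up to logarithms, and Wu et al.\ (2019) obtained $O(\lambda^2e^{12\lambda}\alpha^{-4}\log p)$; see also Vuffray et al.\ (2020). Lokhov et al.\ (2018) pointed out that the optimal constant in the exponent was unknown, and placed it between $1$ and $4$. Contaminated samples were considered by Lindgren et al.\ (2018) and Prasad et al.\ (2020). To our knowledge, neither the optimal sample size nor the largest tolerable contamination has been determined, even for inefficient procedures. We determine both up to constant factors and attain them in polynomial time.

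The absence of an edge is a composite hypothesis with many nuisance parameters. Basu et al.\ (2014) test composite hypotheses by fitting restricted and unrestricted models with a density power divergence of exponent $\beta$, and comparing the fits with a second exponent $\gamma$. Their exponents are nonnegative, so that improbable observations are discounted. In an Ising model at low temperature, the improbable observations carry the information about an edge. Our scheme, like theirs, has two exponents, but we take $\beta=-1/2$ and $\gamma=-1$.

For $x\in\{-1,1\}^p$ and $T\subset\{1,\dots,p\}$, write $\chi_T(x)=\prod_{i\in T}x_i$. Fix $t\ge2$ and consider
\begin{equation}
P_\theta(x)\propto\exp\Big\{\sum_{1\le|T|\le t}\theta_T\chi_T(x)\Big\},\qquad
\max_i\sum_{T\ni i}|\theta_T|\le\lambda. \label{model}
\end{equation}
The bound $\lambda$ on the width is known, and $\Theta$ denotes the resulting parameter space. The Ising model, with external fields allowed, is the case $t=2$. Two vertices are adjacent if they belong to some $T$ with $\theta_T\ne0$.

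We call $S$ \emph{terminal} if $2\le|S|\le t$ and $\theta_T=0$ for all $T\supsetneq S$. Every set of size $t$ is terminal. Let $\Theta_\alpha$ consist of those $\theta\in\Theta$ for which each terminal set has $\theta_S=0$ or $|\theta_S|\ge\alpha$. We study two problems, each to be solved with probability at least $1-\delta$:
\begin{itemize}
\item[(E)] for every $\theta\in\Theta$, estimate all $\theta_S$ with $|S|=t$ with error less than $\alpha/2$;
\item[(G)] for every $\theta\in\Theta_\alpha$, recover the graph.
\end{itemize}
The observations $X_1,\dots,X_n$ are independent with a common law $G$ such that $\TV(G,P_\theta)\le\epsilon$. This includes Huber's model $G=(1-\epsilon)P_\theta+\epsilon Q$, and $\epsilon=0$ is the usual setting.

For positive functions $h$ and $f$ on a finite set, the density power divergence of Basu et al.\ (1998), divided by $1+\beta$, is
\begin{equation}
d_\beta(h,f)=\sum_y\Big\{\frac{f^{1+\beta}(y)}{1+\beta}-\frac{f^\beta(y)h(y)}{\beta}+\frac{h^{1+\beta}(y)}{\beta(1+\beta)}\Big\}. \label{dpd}
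\end{equation}
Its limit at $\beta=-1$ is the Itakura--Saito divergence
\begin{equation}
d_{-1}(h,f)=\sum_y\psi\Big(\log\frac{h(y)}{f(y)}\Big),\qquad \psi(l)=e^l-1-l\ge0. \label{IS}
\end{equation}
In both formulas, the only term involving $h$ and $f$ together is linear in $h$. Competing fits can thus be compared through sample averages.

Section \ref{sec:restricted} constructs the restricted estimators. Section \ref{sec:test} contains the main upper and lower bounds. Section \ref{sec:ising} specializes them to the Ising model and relates the method to interaction screening. Section \ref{sec:tuning} explains the choice of exponents, and Section \ref{sec:end} concludes. The longer proofs are in the Appendix.

Throughout, $P=P_\theta$, and $P\phi$ is the expectation of $\phi$ under $P$. The letters $c$ and $C$, with or without subscripts, denote positive constants depending only on $t$. Those without subscripts may change from line to line.

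\section{Restricted Density Power Divergence Estimators}\label{sec:restricted}

Fix a set $S$ of size $s$, with $2\le s\le t$. The procedure below is defined for every such set, and in the analysis we assume that $S$ is terminal. Write $x=(y,z)$, where $y$ collects the coordinates in $S$, and put
\[
K=2^s,\quad \Lambda=s\lambda+1,\quad B=Ke^{2\Lambda},\quad
\cT=\{T:|T|\le t,\ \emptyset\ne T\cap S\ne S\}.
\]
A \emph{potential} is a function $v=\vartheta_S\chi_S+\sum_{T\in\cT}\vartheta_T\chi_T$. It defines the conditional law
\[
f_v(y|z)=e^{v(y,z)}\Big/\sum_{y'}e^{v(y',z)},
\]
and $f_v\ge1/B$ whenever $\|v\|_\infty\le\Lambda$. The conditional law of $y$ given $z$ under $P$ is $h=f_{v^*}$, where $v^*$ has the true coefficients. By (\ref{model}),
\begin{equation}
|\theta_S|+\sum_{T\in\cT}|\theta_T|\le s\lambda. \label{l1}
\end{equation}
Divergences between conditional laws are taken over $y$, and are therefore functions of $z$.

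The first lemma shows that weighting an observation by $f^{-1}$ corrects any preliminary value of $\theta_S$, with a bias of at most $d_{-1}$.

\begin{lemma}\label{lem:bias}
Let $v$ be a potential with leading coefficient $\vartheta_S$, and let $f=f_v$ and $l=\log(h/f)$. For every $z$,
\begin{gather}
\frac1K\sum_y\chi_S(y)\,l(y,z)=\theta_S-\vartheta_S, \label{contrast}\\
\Big|\vartheta_S+\frac1K\sum_y\chi_S(y)\frac{h(y|z)}{f(y|z)}-\theta_S\Big|\le d_{-1}(h,f). \label{bias}
\end{gather}
\end{lemma}

\begin{proof}
The function $l$ differs from $v^*-v$ by a function of $z$. Each $T\in\cT$ omits a coordinate of $S$, so $\sum_y\chi_S\chi_T=0$. Also $\sum_y\chi_S=0$. This proves (\ref{contrast}). Since $h/f=1+l+\psi(l)$, the left side of (\ref{bias}) equals $K^{-1}|\sum_y\chi_S\psi(l)|$.
\end{proof}

It thus suffices to make $d_{-1}$ of order $\sqrt{B\log p/n}$. We achieve this by fitting with a different exponent. The minimum of $d_{-1/2}(h,af)$ over scalars $a>0$ is an increasing function of the mean, under $h$, of
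\begin{equation}
f^{-1/2}(y|z)\sum_{y'}f^{1/2}(y'|z). \label{crit}
\end{equation}
This is the scale-free form of the criterion (Jones et al., 2001). It is also a version of the minimum probability flow objective of Sohl-Dickstein et al.\ (2011). With $\rho=h/f$, its mean derivative at $v$ in the direction $v^*-v$ is $-\cJ(h,f)/2$, where, suppressing $z$,
\begin{equation}
\cJ(h,f)=\frac12\sum_{y,y'}\sqrt{f(y)f(y')}\,\{\rho(y)-\rho(y')\}\log\frac{\rho(y)}{\rho(y')}. \label{J}
\end{equation}
The following inequality links the two exponents.

\begin{lemma}\label{lem:compare}
Let $v$ be a potential with $\|v\|_\infty\le\Lambda$ and $\Delta=|\vartheta_S-\theta_S|\le1$. For every $z$,
\[
d_{-1}(h,f_v)\le C\Big\{\frac{\sqrt B}{\Lambda}\,\cJ(h,f_v)+\Delta^2\Big\}.
\]
\end{lemma}

\begin{proof}
Given in the Appendix.
\end{proof}

The factor $1/\Lambda$ will cancel the radius of the parameter set. The term $\Delta^2$ will be controlled by restricting $\vartheta_S$ to a short interval. Put
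\[
m=\lfloor n/2\rfloor,\qquad L=\log(10p^t/\delta),\qquad \tau=\sqrt{L/m},\qquad \eta=\tau\sqrt B,
\]
and assume $\eta\le1$. Consider the composite hypotheses
\[
H_k:\ \theta_S\in I_k=[k\sqrt\eta,(k+1)\sqrt\eta],
\]
for the integers $k$ such that $I_k$ meets $[-\lambda,\lambda]$. Let $R_k=s\lambda-\min_{a\in I_k}|a|$. Let $\mathcal E_k$ be the list of the $N=4|\cT|\le4tp^{t-1}$ potentials
\[
a\chi_S\pm R_k\chi_T,\qquad a\text{ an endpoint of }I_k,\quad T\in\cT.
\]
Each has supremum norm at most $\Lambda$. Their convex hull consists of the potentials with $\vartheta_S\in I_k$ and $\sum_{T\in\cT}|\vartheta_T|\le R_k$. By (\ref{l1}), it contains $v^*$ when $H_k$ holds.

We apply the exponentiated gradient method (Kivinen and Warmuth, 1997) to (\ref{crit}) on this hull. Klivans and Meka (2017) used multiplicative updates in a related way for single vertices. Start from the uniform distribution $\pi_1$ on $\mathcal E_k$. For $i=1,\dots,m$, with $X_i=(Y_i,Z_i)$, define
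\begin{align}
v_i&=\sum_{e\in\mathcal E_k}\pi_i(e)\,e,\qquad f_i=f_{v_i},\notag\\
g_i(e)&=\frac1\Lambda\sum_y\Big\{\frac{f_i(y|Z_i)}{f_i(Y_i|Z_i)}\Big\}^{1/2}\{e(Y_i,Z_i)-e(y,Z_i)\},\label{update}\\
\pi_{i+1}(e)&\propto\pi_i(e)\exp\{\tau g_i(e)\}.\notag
\end{align}
The \emph{restricted estimator} under $H_k$ is the equally weighted collection of these $m$ fits. When the index $k$ matters, we denote the fits by $f_{k,i}$ and their leading coefficients by $\vartheta_{k,i}$. The loss of the restricted estimator is
\[
D_k=\frac1m\sum_{i=1}^mP\,d_{-1}(h,f_{k,i}).
\]

\begin{theorem}\label{thm:restricted}
Suppose that $S$ is terminal, that $H_k$ holds and that $\eta+\epsilon B\le c$. Then, with probability at least $1-e^{-L}$,
\[
D_k\le C(\eta+\epsilon B).
\]
\end{theorem}

\begin{proof}
Given in the Appendix.
\end{proof}

\section{Testing for Interactions using the Density Power Divergence}\label{sec:test}

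Let $G_m$ be the empirical law of $X_{m+1},\dots,X_{2m}$. Define
\begin{align*}
\ell_k(x)&=\frac1m\sum_{i=1}^m\Big\{\frac1{f_{k,i}(y|z)}+\sum_{y'}\log f_{k,i}(y'|z)\Big\},\\
A_k(x)&=\frac1m\sum_{i=1}^m\Big\{\vartheta_{k,i}+\frac{\chi_S(y)}{Kf_{k,i}(y|z)}\Big\}.
\end{align*}
By (\ref{IS}) and (\ref{bias}),
\begin{equation}
P\ell_k=D_k+\text{a term free of }k,\qquad |PA_k-\theta_S|\le D_k. \label{means}
\end{equation}
We select a hypothesis by minimum empirical divergence and then apply the correction:
\begin{equation}
\widehat k=\arg\min_kG_m\ell_k,\qquad \widehat\theta_S=G_mA_{\widehat k}. \label{est}
\end{equation}
Write
\[
r_s=e^{s\lambda}\sqrt{\frac{\log(p/\delta)}n}+\epsilon\,e^{2s\lambda}.
\]

\begin{theorem}\label{thm:upper}
There are constants $c_1$ and $C_1$ with the following property. If $\theta\in\Theta$, $0<\delta<1$ and $r_t\le c_1$, then with probability at least $1-\delta$,
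\[
|\widehat\theta_S-\theta_S|\le C_1r_{|S|}\qquad\text{for every terminal set }S.
\]
The estimators do not use $\epsilon$. All of them can be computed with $O(n^{9/4}p^{2t-1})$ arithmetic operations and evaluations of elementary functions.
\end{theorem}

\begin{proof}
Given in the Appendix.
\end{proof}

In particular, the tests that reject $\theta_S=0$ when $|\widehat\theta_S|>C_1r_{|S|}$ have familywise level $\delta$ over the terminal sets, uniformly in the nuisance parameters.

\begin{corollary}\label{cor:upper}
Let $\alpha\le1$. Problems (E) and (G) are solved in time polynomial in $n$ and $p$ whenever
\[
n\ge C\,e^{2t\lambda}\alpha^{-2}\log(p/\delta)\qquad\text{and}\qquad\epsilon\le c\,\alpha e^{-2t\lambda}.
\]
\end{corollary}

\begin{proof}
Choose the constants so that $r_t\le c_1$ and $C_1r_t<\alpha/2$. This settles (E).

For (G), examine the sets in decreasing order of size, from $t$ down to $2$. Select $S$ if it lies in no previously selected set and $|\widehat\theta_S|>\alpha/2$. Work on the event of Theorem \ref{thm:upper}. Suppose inductively that the selected sets of size above $s$ are exactly the terminal sets of those sizes with nonzero coefficient. A set of size $s$ is then terminal if and only if it lies in no selected set, and in that case the threshold classifies it correctly. This completes the induction. The graph is the union of the cliques on the selected sets.
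\end{proof}

\begin{remark}
The last step of (\ref{est}) is a one-step correction of a familiar semiparametric kind. Tchetgen Tchetgen et al.\ (2010) study doubly robust estimators of conditional odds ratios, and Ren et al.\ (2015) regress a pair of variables on the others in Gaussian graphical models. The additional ingredient here is Lemma \ref{lem:compare}, used together with the restriction to $H_k$. It keeps the nuisance bias within a constant multiple of $r_s$, with no further dependence on $\lambda$.
\end{remark}

\subsection{The Power of Arbitrary Tests}

Both conditions of Corollary \ref{cor:upper} are necessary, whatever the computational cost.

\begin{theorem}\label{thm:lower}
Let $p\ge2t$, $0<\delta\le1/3$ and $0<\alpha\le2^{-t}\min(1,\lambda)$.
\begin{enumerate}
\item[a)] Any procedure that solves (E) or (G) from uncontaminated data needs
\[
n\ge c\,e^{2t\lambda}\alpha^{-2}\log(p/\delta).
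\]
\item[b)] If $\epsilon\ge C\alpha e^{-2t\lambda}$, then no procedure solves (E) or (G) in Huber's model, for any $n$.
\end{enumerate}
Both statements remain true for models with no external field and degree at most $2t-1$.
\end{theorem}

\begin{proof}
Given in the Appendix.
\end{proof}

Consequently, for $p\ge2t$ and $\delta\le1/3$, the minimax error for $\max_{|S|=t}|\widehat\theta_S-\theta_S|$ at confidence $1-\delta$ has exact order $r_t$ throughout the range $r_t\le c\min(1,\lambda)$.

\section{Ising Case: Connection with Interaction Screening}\label{sec:ising}

Taking $t=2$ in Corollary \ref{cor:upper} and Theorem \ref{thm:lower} answers the question of the Introduction.

\begin{corollary}\label{cor:ising}
Let $p\ge4$, $\delta\le1/3$ and $\alpha\le\min(1,\lambda)/4$. For Ising models of width at most $\lambda$, the sample complexity of each of (E) and (G) lies between two universal multiples of
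\[
\frac{e^{4\lambda}}{\alpha^2}\log\frac p\delta.
\]
The largest tolerable contamination level lies between two universal multiples of $\alpha e^{-4\lambda}$. One estimator attains both orders simultaneously in $O(n^{9/4}p^3)$ operations.
\end{corollary}

\begin{remark}
The exponent $4$ is already visible on four vertices. Compare the models whose log-probabilities are, up to normalization,
\[
b(x_1x_2+x_3x_4)\qquad\text{and}\qquad b(x_1x_2+x_3x_4)+\alpha(x_1-x_2)(x_3-x_4).
\]
Their graphs differ by four edges. Yet the added term vanishes unless both strong bonds are broken, an event of probability about $e^{-4b}$. The two laws are completely specified, so knowing the weights attached to each candidate graph does not help. In particular, a sufficient condition proportional to $e^{2\lambda}$, such as the one usually quoted from Santhanam and Wainwright (2012) for known weights, cannot hold on the whole class.
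\end{remark}

The example has couplings of very different sizes. The exponent is still $4$ when the width is expressed as the degree times the largest coupling, as in Vuffray et al.\ (2016).

\begin{theorem}\label{thm:degree}
Let $d\ge3$, $p\ge d^2$, $\alpha\le1/4$, $b\ge1/2$ and $\delta\le1/3$. Consider Ising models with no external field, degree at most $d$, and nonzero couplings of absolute value in $[\alpha,b]$. The sample complexity $n^*$ of graph recovery satisfies
\[
c\,e^{4b(d-2)}\alpha^{-2}\log(p/\delta)\le n^*\le C\,e^{4bd}\alpha^{-2}\log(p/\delta).
\]
\end{theorem}

\begin{proof}
Given in the Appendix.
\end{proof}

There is also a simpler estimator, which uses the exponent $-1$ alone. Let $G_n$ be the empirical law of the whole sample. Let $\widetilde\theta_S$ be the leading coefficient of a potential that minimizes
\begin{equation}
G_ne^{-v}\qquad\text{subject to}\qquad \sum_{T\in\cT}|\vartheta_T|\le s\lambda,\quad\vartheta_S\in\mathbb R, \label{screen}
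\end{equation}
and put $\widetilde\theta_S=0$ if there is no minimizer. This is a convex program. Its objective is the interaction screening objective of Vuffray et al.\ (2016), applied to a block of vertices instead of a single one. Shah et al.\ (2021) use such objectives for general exponential families. The estimator loses a factor $1+\lambda$, but it tolerates a stronger adversary.

\begin{theorem}\label{thm:screen}
Let $n$ independent observations be drawn from $P_\theta$, and let an adversary inspect them and replace at most $\epsilon n$ of them. If $r_t\le c$, then with probability at least $1-\delta$,
\[
|\widetilde\theta_S-\theta_S|\le C(1+\lambda)r_{|S|}\qquad\text{for every terminal set }S.
\]
\end{theorem}

\begin{proof}
Given in the Appendix.
\end{proof}

\section{Choosing the Two Exponents}\label{sec:tuning}

This section is explanatory and is not used in the proofs. In Basu et al.\ (2014), a fit with exponent $\beta$ is described at the model by two matrices. With $u$ denoting the score, they are the sensitivity $J_\beta=\sum uu^Tf^{1+\beta}$ and the variability $K_\beta$, whose leading term is $\sum uu^Tf^{1+2\beta}$. For the unnormalized model $e^v$, the entries of $u$ are the functions $\chi_T$.

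At $\beta=-1$ the density disappears from $J_\beta$. The function $\chi_S$ is then orthogonal to every nuisance score, so errors in the nuisance parameters matter only at second order. This is the source of the improvement from $\alpha^{-4}$ to $\alpha^{-2}$.

At $\beta=-1/2$ the density disappears from the leading term of $K_\beta$. No configuration then dominates the noise, and the nuisance parameters are learned more accurately. Fitting with $-1/2$ and comparing with $-1$ keeps both advantages, and removes the factor $1+\lambda$ of Theorem \ref{thm:screen}.

\section{Concluding Remarks}\label{sec:end}

We have determined, up to constants depending only on the order, the sample size and the contamination level at which a binary Markov random field of given width can be learned. The procedure combines restricted fits under one density power divergence with a comparison under another, and it runs in polynomial time.

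Some refinements are not settled here. For Ising models our running time is cubic in $p$, whereas that of Klivans and Meka (2017) is nearly quadratic. Against an adversary who sees the sample, our error bounds differ by a factor $1+\lambda$. For a fixed degree, Theorem \ref{thm:degree} leaves a factor $e^{8b}$ between its two bounds.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Basu, A., Harris, I. R., Hjort, N. L. and Jones, M. C. (1998). Robust and efficient estimation by minimising a density power divergence. \emph{Biometrika} 85, 549--559.

Basu, A., Mandal, A., Martin, N. and Pardo, L. (2014). Testing composite hypothesis based on the density power divergence. arXiv:1403.0330.

Bresler, G. (2015). Efficiently learning Ising models on arbitrary graphs. \emph{STOC}.

Bresler, G. and Karzand, M. (2020). Learning a tree-structured Ising model in order to make predictions. \emph{Ann. Statist.} 48, 713--737.

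Chen, M., Gao, C. and Ren, Z. (2018). Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{Ann. Statist.} 46, 1932--1960.

Gangrade, A., Nazer, B. and Saligrama, V. (2020). Limits on testing structural changes in Ising models. \emph{NeurIPS}.

Jones, M. C., Hjort, N. L., Harris, I. R. and Basu, A. (2001). A comparison of related density-based minimum divergence estimators. \emph{Biometrika} 88, 865--873.

Kivinen, J. and Warmuth, M. K. (1997). Exponentiated gradient versus gradient descent for linear predictors. \emph{Inform. Comput.} 132, 1--63.

Klivans, A. and Meka, R. (2017). Learning graphical models using multiplicative weights. \emph{FOCS}.

Lindgren, E. M., Shah, V., Shen, Y., Dimakis, A. G. and Klivans, A. (2018). On robust learning of Ising models. \emph{NeurIPS Workshop on Relational Representation Learning}.

Lokhov, A. Y., Vuffray, M., Misra, S. and Chertkov, M. (2018). Optimal structure and parameter learning of Ising models. \emph{Science Advances} 4, e1700791.

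Prasad, A., Srinivasan, V., Balakrishnan, S. and Ravikumar, P. (2020). On learning Ising models under Huber's contamination model. \emph{NeurIPS}.

Ren, Z., Sun, T., Zhang, C.-H. and Zhou, H. H. (2015). Asymptotic normality and optimalities in estimation of large Gaussian graphical models. \emph{Ann. Statist.} 43, 991--1026.

Santhanam, N. P. and Wainwright, M. J. (2012). Information-theoretic limits of selecting binary graphical models in high dimensions. \emph{IEEE Trans. Inform. Theory} 58, 4117--4134.

Shah, A., Shah, D. and Wornell, G. W. (2021). A computationally efficient method for learning exponential family distributions. \emph{NeurIPS}.

Sohl-Dickstein, J., Battaglino, P. B. and DeWeese, M. R. (2011). New method for parameter estimation in probabilistic models: minimum probability flow. \emph{Phys. Rev. Lett.} 107, 220601.

Tchetgen Tchetgen, E. J., Robins, J. M. and Rotnitzky, A. (2010). On doubly robust estimation in a semiparametric odds ratio model. \emph{Biometrika} 97, 171--180.

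Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.

Vuffray, M., Misra, S., Lokhov, A. Y. and Chertkov, M. (2016). Interaction screening: efficient and sample-optimal learning of Ising models. \emph{NeurIPS}.

Vuffray, M., Misra, S. and Lokhov, A. Y. (2020). Efficient learning of discrete graphical models. \emph{NeurIPS}.

Wu, S., Sanghavi, S. and Dimakis, A. G. (2019). Sparse logistic regression learns all discrete pairwise graphical models. \emph{NeurIPS}.
\endgroup

\section*{Appendix}

We use three standard facts.
\begin{itemize}
\item[(F1)] (Hoeffding's lemma.) If $|U|\le b$, then $\log\E e^{\tau U}\le\tau\E U+\tau^2b^2/2$.
\item[(F2)] (Bernstein's inequality.) Let $U$ have variance at most $\sigma^2$ and range of length at most $b$. With probability at least $1-2e^{-x}$, the average of $m$ independent copies lies within $\sqrt{2\sigma^2x/m}+bx/m$ of $\E U$.
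\item[(F3)] (Tsybakov, 2009, Chapter 2.) The two error probabilities of any test between laws $Q_0$ and $Q_1$ have sum at least $1-\frac12\sqrt{\chi^2(Q_1,Q_0)}$, and also at least $\frac12e^{-\mathrm{KL}(Q_1,Q_0)}$. Moreover $\mathrm{KL}\le\chi^2$.
\end{itemize}
We also use the elementary inequalities
\begin{gather}
\tfrac13\min(l^2,|l|)\le\psi(l)\le\tfrac12l^2e^{\max(l,0)},\qquad e^l\le2+2\psi(l)\qquad(l\in\mathbb R),\label{psi1}\\
\psi(l)\le\frac{l(e^l-1)}{\max(1,l)}\qquad(l>0).\label{psi2}
\end{gather}
If $\phi$ has range of length $b$, then $|G\phi-P\phi|\le\epsilon b$. For a conditional law $f\ge1/B$ we have $P(1/f)=P\sum_yh/f$. Hence (\ref{psi1}) gives
\begin{equation}
G(1/f)\le2K+2P\,d_{-1}(h,f)+\epsilon B. \label{inverse}
\end{equation}

\bigskip
\noindent\textbf{Proof of Lemma \ref{lem:compare}}\quad
Fix $z$, and write $f=f_v$, $\rho=h/f$ and $l=\log\rho$. The function $(a-a')\log(a/a')$ is nonnegative and convex in $a'$. In (\ref{J}), bound $\sqrt{f(y')}$ below by $f(y')$, and apply Jensen's inequality to the sum over $y'$. Since $\sum_{y'}f(y')\rho(y')=1$, we obtain
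\begin{equation}
W:=\sum_y\sqrt{Bf(y)}\;l(y)\{e^{l(y)}-1\}\le2\sqrt B\,\cJ(h,f). \label{W}
\end{equation}
All terms of $W$ are nonnegative, and $Bf(y)\ge1$.

A mode of $h$ has mass at least $1/K$. Let $y^*$ be obtained from a mode by flipping all $s$ coordinates. By (\ref{model}), one flip changes $\log h$ by at most $2\lambda$. Every $y\ne y^*$ is within $s-1$ flips of that mode, so $Bh(y)\ge e^{2\lambda}$. For such $y$, the corresponding term of $W$ equals
\[
\sqrt{Bh(y)}\;2\,l(y)\sinh\{l(y)/2\}\ge e^\lambda l(y)^2.
\]
Put $\mu=\max_{y\ne y^*}|l(y)|$. The last display and (\ref{contrast}) give
\begin{equation}
\mu^2\le e^{-\lambda}W,\qquad |l(y)|\le K(\Delta+\mu)\quad\text{for all }y,\text{ including }y^*. \label{mu}
\end{equation}

We now bound $\psi(l(y))$ for an arbitrary $y$, in three cases.
\begin{itemize}
\item If $l(y)>\lambda/2$, then (\ref{psi2}) gives $\psi(l(y))\le W/\max(1,\lambda/2)\le CW/\Lambda$.
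\item If $l(y)\le\lambda/2$ and $\mu\le\Delta$, then $|l(y)|\le2K\Delta\le2K$. By (\ref{psi1}), $\psi(l(y))\le C\Delta^2$.
\item If $l(y)\le\lambda/2$ and $\mu>\Delta$, then $|l(y)|\le2K\mu$. By (\ref{psi1}) and (\ref{mu}),
\[
\psi(l(y))\le2K^2e^{\lambda/2}\mu^2\le2K^2e^{-\lambda/2}W\le CW/\Lambda.
\]
\end{itemize}
Summing over the $K$ values of $y$ and using (\ref{W}) proves the lemma.

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:restricted}}\quad
The map $g_i$ in (\ref{update}) is linear. Since $\sum_y\sqrt{f_i(y|Z_i)}\le\sqrt K$, every $e$ in the convex hull of $\mathcal E_k$ satisfies
\[
|g_i(e)|\le b_i:=2\sqrt{K/f_i(Y_i|Z_i)}\le2\sqrt{KB}.
\]
By (F1),
\[
\log\sum_e\pi_i(e)\exp\{\tau g_i(e)\}\le\tau g_i(v_i)+\tau^2b_i^2/2.
\]
The sum of the left sides over $i$ telescopes to $\log[N^{-1}\sum_e\exp\{\tau\sum_ig_i(e)\}]$. Because $v^*$ lies in the convex hull, this is at least $\tau\sum_ig_i(v^*)-\log N$. Put $\xi_i=g_i(v^*-v_i)$ and $V_i=\xi_i-\tau b_i^2/2$. We have shown that, for every sample,
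\begin{equation}
\tau\sum_{i=1}^mV_i\le\log N. \label{regret}
\end{equation}

Let $\E_i$ denote expectation given $X_1,\dots,X_{i-1}$. For small $c$ we have $\tau b_i\le2\sqrt K\eta\le1/3$. Hence $|V_i|\le3b_i$ and $\tau|V_i|\le1$. The inequality $e^{-x}\le1-x+x^2$, valid for $|x|\le1$, shows that
\[
\exp\sum_{i=1}^m\{-\tau V_i+\tau\E_iV_i-\tau^2\E_iV_i^2\}
\]
has expectation at most one. By Markov's inequality and (\ref{regret}), with probability at least $1-e^{-L}$,
\begin{equation}
\frac1m\sum_i\E_i\xi_i\le\frac{\log N+L}{m\tau}+\frac{10\tau}m\sum_i\E_ib_i^2. \label{mart}
\end{equation}
The first term on the right is at most $C\tau$, because $\log N\le CL$. Since $\E_ib_i^2=4K\,G(1/f_i)$ and $\epsilon B\le1$, inequality (\ref{inverse}) bounds the second term by $C\tau(1+D_k)$.

For the left side, fix $z$ and put $\rho=h/f_i$. The function $v^*-v_i$ differs from $\log\rho$ by a constant. If $X_i$ had law $P$, the mean of $\Lambda\xi_i$ given the past and $Z_i=z$ would therefore be
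\[
\sum_{y,y'}\sqrt{f_i(y)f_i(y')}\,\rho(y)\log\frac{\rho(y)}{\rho(y')}=\cJ(h,f_i),
\]
where the equality follows by symmetrizing in $y$ and $y'$. Since $|\xi_i|\le4\sqrt{KB}$, under $G$ we get
\[
\E_i\xi_i\ge\Lambda^{-1}P\cJ(h,f_i)-8\epsilon\sqrt{KB}.
\]
Substitute these bounds into (\ref{mart}) and multiply by $\sqrt B$. This gives
\[
\frac{\sqrt B}{\Lambda}\cdot\frac1m\sum_iP\cJ(h,f_i)\le C\{\eta(1+D_k)+\epsilon B\}.
\]
Under $H_k$, every $v_i$ has $|\vartheta_{k,i}-\theta_S|^2\le\eta$. Lemma \ref{lem:compare} now yields
\[
D_k\le C\{\eta(1+D_k)+\epsilon B\}.
\]
For $c$ small enough, $C\eta\le1/2$, and the theorem follows.

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:upper}}\quad
Fix a terminal set $S$ and an index $k^*$ for which $H_{k^*}$ holds. Put $r=\eta+\epsilon B$. Then $r\le Cr_s$, so we may make $r$ as small as needed by the choice of $c_1$. Condition on the first $m$ observations, so that $\ell_k$, $A_k$ and $D_k$ are fixed.

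\emph{Distant hypotheses have large loss.} Let $j_k=1+|k-k^*|$. Every $\vartheta_{k,i}$ is at distance at least $(j_k-2)\sqrt\eta$ from $\theta_S$. By (\ref{contrast}), for each $z$ some value of $|\log(h/f_{k,i})|$ is at least that large. Since $j_k$ is an integer and $\eta\le1$, the lower bound in (\ref{psi1}) gives $D_k\ge(j_k-2)\eta/3$. Equivalently,
\begin{equation}
j_k\eta\le2\eta+3D_k. \label{jk}
\end{equation}

\emph{Concentration.} The function $u_k=m^{-1}\sum_i1/f_{k,i}$ takes values in $[0,B]$. By (\ref{inverse}),
\[
Gu_k^2\le B\,Gu_k\le CB(1+D_k).
\]
Moreover $|\ell_k-u_k|\le K\log B\le K\sqrt B$, and $A_k$ differs from a constant by at most $u_k$. Thus both $\ell_k$ and $A_k$ have variance at most $CB(1+D_k)$ under $G$, and range of length at most $CB$.

Apply (F2) to both functions with $x=j_kL$. Each value of $j_k$ occurs at most twice. Hence, outside an event of probability $8\sum_{j\ge1}e^{-jL}\le9e^{-L}$, for all $k$ and $\phi\in\{\ell_k,A_k\}$,
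\begin{align*}
|G_m\phi-G\phi|&\le C\eta\sqrt{j_k(1+D_k)}+C\eta^2j_k\\
&\le C\sqrt{\eta(\eta+D_k)}+C\sqrt\eta\,(\eta+D_k)\\
&\le D_k/2+C\eta.
\end{align*}
The second line uses (\ref{jk}). The third uses the inequality between arithmetic and geometric means, and the smallness of $\eta$. Since $|G\phi-P\phi|\le C\epsilon B$, we conclude that
\begin{equation}
|G_m\phi-P\phi|\le D_k/2+Cr\qquad\text{for all }k\text{ and }\phi\in\{\ell_k,A_k\}. \label{uniform}
\end{equation}

\emph{Conclusion.} The inequality $G_m\ell_{\widehat k}\le G_m\ell_{k^*}$, together with (\ref{means}) and (\ref{uniform}), gives $D_{\widehat k}\le3D_{k^*}+Cr$. By Theorem \ref{thm:restricted}, $D_{k^*}\le Cr$ outside a further event of probability $e^{-L}$. A second use of (\ref{means}) and (\ref{uniform}) gives
\[
|\widehat\theta_S-\theta_S|\le\tfrac32D_{\widehat k}+Cr\le Cr.
\]
There are at most $p^t$ terminal sets, so the total failure probability is at most $10p^te^{-L}=\delta$.

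\emph{Cost.} Since $\eta\ge e^{2\lambda}/\sqrt m$, the number of hypotheses $H_k$ is $O(1+\lambda/\sqrt\eta)=O(m^{1/4})$. For each of them, the recursion (\ref{update}) costs $O(mN)$ operations, and the evaluation of $G_m\ell_k$ and $G_mA_k$ costs $O(m^2N)$. Summing over $S$ gives $O(n^{9/4}p^{2t-1})$.

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:lower}}\quad
Form $M=\lfloor p/(2t)\rfloor$ disjoint groups of vertices. Group $j$ consists of $t$ disjoint pairs $(u_{ji},w_{ji})$, $1\le i\le t$. Under $P_0$, each pair has coupling $b=\lambda-2^{t-1}\alpha$ and all other coefficients vanish. The assumptions give $b\ge\alpha$ and $b\ge\lambda-1/2$. For $1\le j\le M$, let
\begin{equation}
P_j\propto e^{\alpha F_j}P_0,\qquad F_j(x)=\prod_{i=1}^t(x_{u_{ji}}-x_{w_{ji}}). \label{alt}
\end{equation}
Expanding $F_j$ gives $2^t$ monomials of degree $t$, and each vertex of the group lies in $2^{t-1}$ of them. All these models therefore belong to $\Theta_\alpha$, have no external field, and have degree at most $2t-1$.

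Each $P_j$ differs from $P_0$ in its graph, and by $\alpha$ in some coefficient of order $t$. A solution of (E) or (G) thus gives a test of $P_0$ against $\{P_1,\dots,P_M\}$ whose error probabilities are all at most $\delta$.

Under $P_0$ the variables $\alpha F_j$ are independent and symmetric, with values in $\{0,\pm a\}$, where $a=2^t\alpha\le1$. Each is nonzero with probability
\[
q=(1+e^{2b})^{-t}\le e^te^{-2t\lambda}.
\]
By symmetry $P_0e^{\alpha F_j}\ge1$, and so
\begin{equation}
\kappa:=\chi^2(P_j,P_0)\le P_0e^{2\alpha F_j}-1=q(\cosh2a-1)\le3a^2q. \label{kappa}
\end{equation}

For part a), the likelihood ratios $dP_j/dP_0$ are independent under $P_0$. Hence
\[
\chi^2\Big(\frac1M\sum_jP_j^{\otimes n},P_0^{\otimes n}\Big)=\frac{(1+\kappa)^n-1}M.
\]
Since $\delta\le1/3$, (F3) shows that this quantity is at least $4/9$. Thus
\[
n\kappa\ge\log(1+4M/9)\ge c\log p.
\]
The second bound in (F3), applied to $P_0^{\otimes n}$ and $P_1^{\otimes n}$, gives $n\kappa\ge\log\{1/(4\delta)\}$. Together these yield $n\kappa\ge c\log(p/\delta)$, and (\ref{kappa}) proves part a).

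Part b) uses the standard two-point argument for Huber's model (see Chen et al., 2018). We have
\[
\TV(P_0,P_1)\le P_0|e^{\alpha F_1}-1|\le2aq\le C\alpha e^{-2t\lambda}\le\epsilon.
\]
The measure $(1-\epsilon)\max(P_0,P_1)$ therefore has mass at most $(1-\epsilon)(1+\epsilon)\le1$. Add mass arbitrarily to make it a probability law. This law is an $\epsilon$-contamination of both $P_0$ and $P_1$, so every procedure fails with probability at least $1/2$ for one of them.

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:degree}}\quad
The upper bound is Corollary \ref{cor:upper} with $t=2$ and $\lambda=bd$.

For the lower bound we use ferromagnetic cliques, a device of Santhanam and Wainwright (2012). In the preceding construction with $t=2$, replace each pair by a clique on $d-1$ vertices, with all couplings equal to $b$ and two marked vertices $u$ and $w$. Define $P_j$ by (\ref{alt}), using the marked vertices. All degrees are at most $d$. The number of groups is $M=\lfloor p/(2d-2)\rfloor\ge\lfloor\sqrt p/2\rfloor\ge1$.

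Put $\nu=d-3$. Consider a configuration of one clique in which $x_u=-1$, $x_w=1$, and exactly $i$ of the other $\nu$ spins equal $-1$. It cuts $(i+1)(\nu+1-i)=d-2+i(\nu-i)$ edges. Comparing with the two constant configurations, and using symmetry under a global flip, we find
\begin{align*}
P_0(x_u\ne x_w)&\le e^{-2b(d-2)}\sum_{i=0}^\nu\binom\nu ie^{-2bi(\nu-i)}\\
&\le2e^{-2b(d-2)}(1+e^{-b\nu})^\nu\le2e\cdot e^{-2b(d-2)}.
\end{align*}
The second inequality uses $2(\nu-i)\ge\nu$ for $i\le\nu/2$, and the third uses $\nu e^{-\nu/2}\le1$. Hence (\ref{kappa}) holds with $q\le Ce^{-4b(d-2)}$. The argument for part a) of Theorem \ref{thm:lower} again gives $n\kappa\ge c\log(p/\delta)$, which completes the proof.

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:screen}}\quad
Fix a terminal set $S$ and put $w=e^{-v^*}/Pe^{-v^*}$. By (\ref{l1}), $w\le e^{2s\lambda}$, and hence $Pw^2\le e^{2s\lambda}$. Under the probability law $wP$, the block $y$ is uniform and independent of $z$. Thus $P(w\chi_U)=0$ whenever $U$ meets $S$. This applies to $S$ itself, to each $T\in\cT$, and to each symmetric difference $S\triangle T$ with $T\in\cT$.

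Write $Q_n\phi=G_n(w\phi)$. Apply (F2) to the original sample and take a union bound. The replacements change each of the averages below by at most $2\epsilon e^{2s\lambda}$. With probability at least $1-\delta$, for all terminal $S$ and all the sets $U$ just listed, we therefore have
\[
|Q_n1-1|\le\zeta,\qquad|Q_n\chi_U|\le\zeta,\qquad\text{where }\zeta=Cr_s\le1/4.
\]
In particular, both signs of $\chi_S$ occur in the sample, so (\ref{screen}) has a minimizer $\widetilde v$.

Put $u=\widetilde v-v^*$ and $\Delta=\widetilde\theta_S-\theta_S$. The coefficients of $u$ indexed by $\cT$ have absolute sum at most $2s\lambda$. Consequently
\[
|Q_nu|\le\zeta(|\Delta|+2s\lambda),\qquad|Q_n(\chi_Su)-\Delta|\le\zeta(|\Delta|+2s\lambda).
\]
Since $v^*$ is feasible, $Q_ne^{-u}\le Q_n1$. Equivalently, $Q_n\psi(-u)\le Q_nu$. Since $\vartheta_S$ is unconstrained, the derivative of the objective in this coordinate vanishes at $\widetilde v$:
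\[
0=Q_n(\chi_Se^{-u})=Q_n\chi_S-Q_n(\chi_Su)+Q_n\{\chi_S\psi(-u)\}.
\]
The last term is at most $Q_n\psi(-u)$ in absolute value. Combining these relations gives
\[
|\Delta|\le\zeta+2\zeta(|\Delta|+2s\lambda).
\]
Because $\zeta\le1/4$, it follows that $|\Delta|\le2\zeta(1+4s\lambda)$, as claimed.

\end{document}
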